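\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fS}{\mathfrak{S}}
\DeclareMathOperator{\Tr}{Tr}
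\DeclareMathOperator{\hgt}{ht}

\title{Sums of twenty fifth powers of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every sufficiently large even integer is a sum of twenty fifth powers of primes. This gives $H(5)\leq 20$ in the Waring--Goldbach problem, improving the bound $H(5)\leq 21$ obtained by Kawada and Wooley in 2001. Twelve of the primes can be taken to form two patterns of the shape $\{h\pm x,\,h\pm y,\,h\pm(x+y)\}$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $H(5)$ be the least $s$ such that every sufficiently large integer of the same parity as $s$ is a sum of $s$ fifth powers of primes. Bounding this number is the quintic case of the Waring--Goldbach problem. We prove the following.

\begin{theorem}\label{thm:twenty}
Every sufficiently large even integer is a sum of twenty fifth powers of primes. In other words, $H(5)\leq 20$.
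\end{theorem}

Hua~\cite{Hua38,Hua65} obtained $H(5)\leq 33$ and later $H(5)\leq 25$, and Thanigasalam~\cite{Th} reached $H(5)\leq 23$. The best bound known until now was $H(5)\leq 21$, due to Kawada and Wooley~\cite{KW01}. The subsequent advances of Zhao~\cite{Zh} on fourth and sixth powers, and of Kumchev and Wooley~\cite{KuW} on seventh and higher powers, left it unchanged. If the variables need not be prime, then seventeen fifth powers suffice by work of Vaughan and Wooley~\cite{VW}. That result, like the recent linear bound of Chow and Dietmann~\cite{CD} in Waring's problem, uses variables that factorise. The true value of $H(5)$ is expected to be much smaller than $20$, and we do not determine it.

The representations that we find have additional structure. For integers $h,x,y$, call the sextuple
\[
(h+x,\ h-x,\ h+y,\ h-y,\ h+x+y,\ h-x-y)
\]
a \emph{hexagon} with \emph{centre} $h$ and \emph{norm} $Q=x^2+xy+y^2$. Call it a \emph{prime hexagon} if all its entries are prime. The fifth powers of the entries add up to
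\begin{equation}\label{eq:identity}
6h^5+40h^3Q+20hQ^2,
\end{equation}
which depends only on the centre and the norm. Kawada and Wooley~\cite{KW98} used this identity to study sums of fifth powers of integers.

\begin{theorem}[Main result]\label{thm:main}
For every sufficiently large even integer $N$, there are at least $N^{3/2}$ tuples of primes $(p_1,\ldots,p_{20})$ such that
\[
N=p_1^5+\cdots+p_{20}^5
\]
and both $(p_9,\ldots,p_{14})$ and $(p_{15},\ldots,p_{20})$ are hexagons.
\end{theorem}

\subsection{Main quantitative result}

From now on $w$ is a large fixed integer, and $N$ is an even integer that is large in terms of $w$. We write
\[
W=w!,\qquad P=N^{1/5}/w,\qquad L=\log P.
\]
Let $\delta=c_0/2$, where $c_0\in(0,1)$ is the absolute constant in Theorem~\ref{thm:leng} below.

\begin{definition}[Definition of $\cD$, $R$, $M$ and $\Phi$]\label{def:D}
Let $K=\lceil 15/\delta\rceil$ and $E=\lfloor L^\delta\rfloor$, and let $\ell_1<\cdots<\ell_K$ be the first $K$ primes congruent to $1$ modulo $3$. Put
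\[
\cD=(\ell_1\cdots\ell_K)^E,\qquad R=W^2\cD,\qquad M=\frac{P^2}{16R},
\]
and
\[
\Phi(h,n)=6h^5+120Rh^3n+180R^2hn^2.
\]
\end{definition}

Thus $\Phi(h,n)$ is the value of \eqref{eq:identity} at $Q=3Rn$. We assume that $w>\ell_K$, and we note that
\begin{equation}\label{eq:Rsize}
R=\exp(O(L^\delta))=P^{o(1)}.
\end{equation}

\begin{definition}[Definition of $\cH_1$, $\cH_2$, $\cN$ and $g$]\label{def:g}
Let $\sigma_1=1$. Let $\sigma_2=1$ if $N\equiv\pm1\pmod{11}$, and $\sigma_2=-1$ otherwise. Put
\begin{align*}
\cH_i&=\{h\in\Z:\ P<h\leq 2P,\ h\equiv\sigma_i \ (\mathrm{mod}\ W)\}\qquad(i=1,2),\\
\cN&=\{1\leq n\leq M:\ \text{every prime factor of $n$ is congruent to $1$ modulo $3$}\}.
\end{align*}
Set $g(h,n)=1$ if $n\in\cN$ and there is a prime hexagon with centre $h$ and norm $3Rn$. Otherwise set $g(h,n)=0$.
\end{definition}

The remaining eight primes are taken from the intervals $(P_j,2P_j]$, where
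\begin{equation}\label{eq:ranges}
\begin{gathered}
P_1=\tfrac23N^{1/5},\qquad P_2=P_3=P^{22/25},\\
P_4=P,\qquad P_5=P^{5/6},\qquad P_6=P^{7/10},\qquad P_7=P_8=P^{77/125}.
\end{gathered}
\end{equation}
Their weighted representation function is
\[
\rho(m)=\frac{1}{P_1\cdots P_8}\sum_{\substack{p_1^5+\cdots+p_8^5=m\\ P_j<p_j\leq 2P_j}}(\log p_1)\cdots(\log p_8).
\]
For real-valued weights $u_1,u_2$, define
\[
S(u_1,u_2)=\frac{1}{|\cH_1||\cH_2||\cN|^2}\sum_{\substack{h_1\in\cH_1\\ h_2\in\cH_2}}\ \sum_{n_1,n_2\leq M}u_1(h_1,n_1)u_2(h_2,n_2)\,\rho\big(N-\Phi(h_1,n_1)-\Phi(h_2,n_2)\big).
\]

\begin{theorem}[Main quantitative result]\label{thm:quant}
If $w$ is a sufficiently large absolute constant, then $S(g,g)\gg 1/N$ for all sufficiently large even $N$.
\end{theorem}

\begin{remark}
The letter $\eps$ denotes an arbitrarily small positive number, which may change from line to line. Implied constants may depend on $\eps$, but they do not depend on $w$ unless $w$ appears as a subscript. Since $N$ is large, any factor depending only on $w$, and any fixed power of $R$, can be absorbed into $P^\eps$. We write $[X]=\{1,\ldots,\lfloor X\rfloor\}$ and $e(\alpha)=e^{2\pi i\alpha}$, and $\E$ denotes an average over a finite set.
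\end{remark}

We have $P_1\cdots P_8\geq P^{6.525}$, and Lemma~\ref{lem:wirsing} below gives $|\cH_i||\cN|=P^{3-o(1)}$. Each tuple $(h_1,n_1,h_2,n_2,p_1,\ldots,p_8)$ therefore contributes at most $P^{-12.52}$ to $S(g,g)$. By Theorem~\ref{thm:quant}, at least $N^{3/2}$ tuples make a non-zero contribution. Each of them gives a representation of $N$ of the kind required in Theorem~\ref{thm:main}. Different tuples give different representations, because a hexagon determines its centre and its norm. So Theorems~\ref{thm:twenty} and~\ref{thm:main} both follow from Theorem~\ref{thm:quant}.

\subsection{On the choice of $P_1,\ldots,P_8$}

The ranges \eqref{eq:ranges} form two chains of diminishing ranges, of lengths three and five. We will majorise $g$ by a sieve weight of level $D$, and two demands on $D$ compete. The majorant must have less than twice the mass of $g$, which requires $D>P^{1/2}$. The minor arc estimate requires $P_1\cdots P_8>P^6D$. Both hold, with a small power of $P$ to spare, for
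\begin{equation}\label{eq:level}
D=P^{13/25}.
\end{equation}

\section{Outline of the proof}

We prove Theorem~\ref{thm:quant} in four steps. The first two compare $g$ with a sieve weight $\nu$. The other two evaluate $S(u_1,u_2)$ by the circle method when at least one of the weights is $\nu$. The mass of a weight $u$ is measured by
\[
\langle u\rangle_i=\frac{1}{|\cH_i||\cN|}\sum_{h\in\cH_i}\sum_{n\leq M}u(h,n).
\]

\subsection{Step 1: Finding prime hexagons using Gowers uniformity}

One expects a proportion of about $L^{-6}$ of all hexagons of size $P$ to be prime. The factor $\cD$ ensures that at least $L^{15}$ hexagons have centre $h$ and norm $3Rn$ whenever $n\in\cN$. We show that one of them is nearly always prime.

\begin{proposition}[First main estimate]\label{prop:first}
For $i\in\{1,2\}$ we have
\[
\langle g\rangle_i=1+O(1/\log w).
\]
\end{proposition}

The proof, in Section~\ref{sec:first}, uses a device of Richter and Ter\"av\"ainen~\cite[Section~4]{RT}. They average over the factorisations of a product of high powers of a few primes, apply the Cauchy--Schwarz inequality, and control the resulting linear forms by a Gowers norm. We carry this out with factorisations in the Eisenstein integers. Gowers norms were earlier applied to linear forms arising from multiplication in a quadratic field by Frantzikinakis and Host~\cite{FH} and by Green and Sawhney~\cite{GS}.

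\subsection{Step 2: Constructing a majorant using the half-dimensional sieve}

Proposition~\ref{prop:first} trades six primality conditions for the single condition $n\in\cN$. This is a sieve condition of dimension $1/2$, so it has an efficient majorant.

\begin{proposition}[Second main estimate]\label{prop:second}
There are real numbers $\lambda_d$ with $|\lambda_d|\leq1$, supported on the integers $d\leq D$ coprime to $3$, such that the function
\[
\nu(n)=1_{n\equiv1\ (\mathrm{mod}\ 3)}\sum_{d\mid n}\lambda_d
\]
satisfies $\nu\geq 1_{\cN}$ and
\[
1\leq C_\nu\leq 1.97,\qquad\text{where}\quad C_\nu=\frac1{|\cN|}\sum_{n\leq M}\nu(n).
\]
\end{proposition}

This is proved in Section~\ref{sec:second}. We regard $\nu$ as a function of $(h,n)$ that does not depend on $h$. Then $0\leq g\leq\nu\ll P^\eps$ for $n\leq M$, and $\langle\nu\rangle_i=C_\nu$.

\subsection{Step 3: Bounding the minor arcs}

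Define
\[
f_j(\alpha)=\frac1{P_j}\sum_{P_j<p\leq2P_j}(\log p)e(\alpha p^5),\qquad
G_i(\alpha;u)=\frac{1}{|\cH_i||\cN|}\sum_{h\in\cH_i}\sum_{n\leq M}u(h,n)e(\alpha\Phi(h,n)),
\]
and $F=f_1\cdots f_8$. By orthogonality,
\begin{equation}\label{eq:circle}
S(u_1,u_2)=\int_0^1G_1(\alpha;u_1)G_2(\alpha;u_2)F(\alpha)e(-\alpha N)\dd\alpha.
\end{equation}
For a reduced fraction $a/q$, write
\[
\hgt(\alpha;a/q)=q+P^5|q\alpha-a|,
\]
and let $\hgt(\alpha)$ be the minimum of this quantity over all reduced fractions. If $a/q\neq a'/q'$, then $1\leq q'|q\alpha-a|+q|q'\alpha-a'|$. It follows that
\begin{equation}\label{eq:unique}
\text{for each $\alpha\in\R$, at most one reduced fraction has }\hgt(\alpha;a/q)\leq P^2.
\end{equation}
Let $\fM(T)=\{\alpha\in\R/\Z:\hgt(\alpha)\leq T\}$. The major arcs are $\fM=\fM(P^{1/10})$, and the minor arcs $\fm$ are their complement.

\begin{proposition}[Third main estimate]\label{prop:third}
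Let $u_1,u_2\in\{g,\nu\}$, with at least one of them equal to $\nu$. Then
\[
\int_{\fm}|G_1(\alpha;u_1)G_2(\alpha;u_2)F(\alpha)|\dd\alpha\ll P^{-5-1/3000}.
\]
\end{proposition}

Since $\Phi$ is quadratic in $n$, the sum with weight $\nu$ has a strong pointwise bound. The other sum is estimated only in mean square, where the size of the weight is all that matters. The details are in Section~\ref{sec:third}.

\subsection{Step 4: Evaluating the major arcs}

The last ingredient, proved in Section~\ref{sec:last}, shows that the main term depends on the weights only through their masses.

\begin{proposition}[Last main estimate]\label{prop:last}
There is a number $\fS_0=\fS_0(N)\gg1$ such that, for $u_1,u_2$ as in Proposition~\ref{prop:third},
\[
\int_{\fM}G_1(\alpha;u_1)G_2(\alpha;u_2)F(\alpha)e(-\alpha N)\dd\alpha
=\frac{3}{10N}\Big(\fS_0\langle u_1\rangle_1\langle u_2\rangle_2+O(1/w)\Big).
\]
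\end{proposition}

We combine the four propositions through an inequality of the kind used in the vector sieve of Br\"udern and Fouvry~\cite{BF}.

\begin{proof}[Proof of Theorem~\ref{thm:quant}]
The form $S$ is bilinear, and $S(\nu-g,\nu-g)\geq0$. Hence
\[
S(g,g)\geq S(g,\nu)+S(\nu,g)-S(\nu,\nu).
\]
By \eqref{eq:circle} and Propositions~\ref{prop:third} and~\ref{prop:last}, the right-hand side equals
\[
\frac3{10N}\Big(\fS_0C_\nu\big(\langle g\rangle_1+\langle g\rangle_2-C_\nu\big)+O(1/w)\Big).
\]
Propositions~\ref{prop:first} and~\ref{prop:second} give $C_\nu\geq1$ and
\[
\langle g\rangle_1+\langle g\rangle_2-C_\nu\geq0.03-O(1/\log w).
\]
None of the implied constants depends on $w$, so $S(g,g)\gg1/N$ once $w$ is large enough.
\end{proof}

\section{Preparatory results}

This section states the external results that we need and proves two elementary lemmas.

\subsection{Gowers uniformity of the primes}

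For a prime $N'$ and a function $f\colon\Z/N'\Z\to\R$, the Gowers norm of order $s$ is given by
\[
\|f\|_{U^s}^{2^s}=\E_{x,h_1,\ldots,h_s\in\Z/N'\Z}\prod_{J\subset[s]}f\Big(x+\sum_{j\in J}h_j\Big).
\]

Let $X\geq3$ be an integer and put $Y=\exp((\log X)^{1/10})$. By the Landau--Page theorem, at most one primitive character $\widetilde\chi$ of conductor $\widetilde q\leq Y$ has an $L$-function with a real zero $\widetilde\beta\geq1-1/(1000\log Y)$. If it exists, then $\widetilde\chi$ is quadratic and $\widetilde\beta$ is unique, and we call $\widetilde\beta$ the Siegel zero. If not, we put $\widetilde\chi=0$ and $\widetilde q=\widetilde\beta=1$. The Siegel model of Tao and Ter\"av\"ainen~\cite{TT} is
\[
\widetilde\Lambda(n)=\big(1-\widetilde\chi(n)n^{\widetilde\beta-1}\big)\prod_{p\leq Y}\Lambda_p(n),\qquad\text{where}\quad\Lambda_p(n)=\frac{p}{p-1}1_{p\nmid n}.
\]
It satisfies $0\leq\widetilde\Lambda\ll\log X$. The next theorem is due to Leng~\cite{Le} and rests on the inverse theorem of Leng, Sah and Sawhney~\cite{LSS}. For the formulation used here, see \cite[Proposition~4.6]{MTW}.

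\begin{theorem}[Gowers norm bound]\label{thm:leng}
There is an absolute constant $c_0\in(0,1)$ with the following property. If $N'>2^{14}X$ is prime and $[X]$ is viewed as a subset of $\Z/N'\Z$, then
\[
\|(\Lambda-\widetilde\Lambda)1_{[X]}\|_{U^{13}}\ll\exp(-(\log X)^{c_0}).
\]
\end{theorem}

We pair it with the generalised von Neumann inequality of Green and Tao~\cite{GT}, in the form given in \cite[Theorem~2.3]{GW}.

\begin{lemma}\label{lem:gvn}
Let $t\geq3$, let $N'$ be prime, and let $\psi_1,\ldots,\psi_t$ be non-zero, pairwise non-proportional linear forms on $(\Z/N'\Z)^3$. For all $\phi_1,\ldots,\phi_t\colon\Z/N'\Z\to[-1,1]$ we have
\[
\Big|\E_{v\in(\Z/N'\Z)^3}\prod_{j=1}^t\phi_j(\psi_j(v))\Big|\leq\min_j\|\phi_j\|_{U^{t-1}}.
\]
\end{lemma}

\subsection{The half-dimensional sieve}

Let $\gamma_0$ be Euler's constant, and put
\[
\mathcal V(z)=\prod_{\substack{p<z\\ p\equiv2\ (\mathrm{mod}\ 3)}}\Big(1-\frac1p\Big).
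\]
By Mertens' theorem for arithmetic progressions, there is a constant $c_1>0$ such that
\begin{equation}\label{eq:mertens}
\mathcal V(z)=c_1(\log z)^{-1/2}\big(1+O(1/\log z)\big).
\end{equation}
Sifting by these primes is therefore a problem of dimension $1/2$. In this dimension the upper bound function of the Rosser--Iwaniec sieve is $2(e^{\gamma_0}/(\pi s))^{1/2}$ for $0<s\leq2$; see \cite{Iw} or \cite[Theorem~11.12 and Chapter~14]{FI}. At $s=2$ this gives the following statement.

\begin{lemma}\label{lem:halfdim}
Let $D$ be large and $z=D^{1/2}$. Let $\Pi$ be the product of the primes $p<z$ with $p\equiv2\pmod3$. There are $\lambda_d\in\{-1,0,1\}$, supported on the divisors $d\leq D$ of $\Pi$, such that $\sum_{d\mid n}\lambda_d\geq1_{(n,\Pi)=1}$ for all $n$ and
\[
\sum_d\frac{\lambda_d}{d}\leq\Big(\big(2e^{\gamma_0}/\pi\big)^{1/2}+o(1)\Big)\mathcal V(z)\qquad(D\to\infty).
\]
\end{lemma}

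\begin{lemma}\label{lem:wirsing}
We have $|\cN|\sim\frac23(e^{\gamma_0}/\pi)^{1/2}M\mathcal V(M)$. In particular, $|\cN|\asymp ML^{-1/2}$.
\end{lemma}

\begin{proof}
Wirsing's theorem~\cite[Satz~1]{Wi}, applied to the indicator function of the integers composed of primes $p\equiv1\pmod3$, gives
\[
|\cN|\sim\frac{e^{-\gamma_0/2}}{\Gamma(1/2)}\,\frac{M}{\log M}\prod_{\substack{p\leq M\\ p\equiv1\ (\mathrm{mod}\ 3)}}\Big(1-\frac1p\Big)^{-1}.
\]
By Mertens' theorem, the product is asymptotic to $\frac23e^{\gamma_0}(\log M)\mathcal V(M)$.
\end{proof}

\subsection{Diminishing ranges}

The next lemma is a weighted form of a theorem of Davenport~\cite{Da}; see also \cite[Chapter~6]{Va}. We reproduce his argument so that the numerical conditions can be checked here.

\begin{lemma}\label{lem:davenport}
Let $k\in\{2,3\}$, $0<\theta\leq2^{1-k}$, $C\geq1$ and $X\geq2$. Let $\cA\subset[CX^{4+\theta}]$ satisfy
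\[
|\cA|\leq CX^{k+1-(2^k-1)\theta}.
\]
Let $A(\alpha)=\sum_{a\in\cA}r(a)e(\alpha a)$ with $1\leq r(a)\leq X^C$, and let $f(\alpha)=\sum_{X<x\leq2X}c_xe(\alpha x^5)$ with $|c_x|\leq1$. Then
\[
\int_0^1|fA|^2\dd\alpha\ll_CX^{1+\eps}\int_0^1|A|^2\dd\alpha.
\]
\end{lemma}

\begin{proof}
Implied constants in this proof may depend on $C$. Split $\cA$ into $O(\log X)$ sets, on each of which $r$ varies by a factor of at most $2$. By the Cauchy--Schwarz inequality and orthogonality, it is enough to show that the equation
\[
x^5+a=y^5+b\qquad(X<x,y\leq2X,\quad a,b\in\cA)
\]
has $O(X^{1+\eps}|\cA|)$ solutions for every non-empty $\cA$ satisfying the hypotheses. Every solution has $|x-y|\leq H$, where $H=CX^\theta$.

Let $\Delta_h$ be the forward difference operator with step $h$. For $1\leq i\leq k+1$, let $T_i$ be the number of solutions of
\[
\Delta_{h_1}\cdots\Delta_{h_i}(x^5)+a=b
\]
with $h_1\in[H]$, $h_2,\ldots,h_i\in[X]$, $X<x\leq2X$ and $a,b\in\cA$. The number to be bounded is $O(X|\cA|+T_1)$.

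Take two solutions counted by $T_i$ that share $h_1,\ldots,h_i,b$, and call their remaining variables $(x,a)$ and $(x',a')$. If $x=x'$, the solutions coincide. If $x'>x$, subtraction gives
\[
\Delta_{h_1}\cdots\Delta_{h_i}\Delta_{x'-x}(x^5)+a'=a.
\]
The Cauchy--Schwarz inequality therefore yields $T_i^2\leq HX^{i-1}|\cA|(T_i+2T_{i+1})$ for $i\leq k$. In terms of $t_i=T_i/(HX^i|\cA|)$, this reads $t_i^2\leq t_i/X+2t_{i+1}$. Hence $t_i\ll X^{-1}+t_{i+1}^{1/2}$, and iteration gives
\[
t_1\ll X^{-2^{1-k}}+t_{k+1}^{2^{-k}}.
\]

Since $k+1\leq4$, the expression $\Delta_{h_1}\cdots\Delta_{h_{k+1}}(x^5)$ is positive, divisible by each $h_i$, and strictly increasing in $x$. The divisor bound thus gives $T_{k+1}\ll X^\eps|\cA|^2$. Consequently
\[
\frac{T_1}{X|\cA|}=Ht_1\ll HX^{-2^{1-k}}+X^\eps\big(H^{2^k-1}|\cA|X^{-k-1}\big)^{2^{-k}}\ll X^\eps.\qedhere
\]
\end{proof}

\subsection{Exponential sum estimates}

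Part (i) of the next lemma is due to Harman~\cite{Ha}, and part (ii) to Ren~\cite{Ren}.

\begin{lemma}\label{lem:primesums}
Let $X\geq2$ and $\alpha=a/q+\beta$ with $(a,q)=1$.
\begin{enumerate}
\item[(i)] If $|\beta|<q^{-2}$, then
\[
\sum_{p\leq X}(\log p)e(\alpha p^5)\ll X^{1+\eps}\big(q^{-1}+X^{-1/2}+qX^{-5}\big)^{1/256}.
\]
\item[(ii)] There is an absolute constant $c_2>0$ such that, with $Q=q(1+X^5|\beta|)$,
\[
\sum_{X<n\leq2X}\Lambda(n)e(\alpha n^5)\ll q^\eps(\log X)^{c_2}\big(X^{1/2}Q^{1/2}+X^{4/5}+XQ^{-1/2}\big).
\]
\end{enumerate}
\end{lemma}

We also need a well-known variant of the usual estimate for sums of minima. Here $\|\cdot\|$ is the distance to the nearest integer.

\begin{lemma}\label{lem:minsum}
Let $1\leq V\leq U$ and $\vartheta\in\R$. There are coprime integers $b$ and $r\geq1$ such that
\[
\sum_{l\leq U}\min\big(V,\|l\vartheta\|^{-1}\big)\ll U\log(2U)\Big(1+\frac{V}{r+UV|r\vartheta-b|}\Big).
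\]
\end{lemma}

\begin{proof}
Whenever $(b,r)=1$ and $|\vartheta-b/r|\leq r^{-2}$, splitting the sum into blocks of length $r$ as in \cite[Lemma~2.2]{Va} bounds it by
\begin{equation}\label{eq:blocks}
\ll(UV/r+U+r)\log(2r).
\end{equation}
By Dirichlet's theorem, choose coprime $b,r$ such that $r\leq U$ and $\lambda=|r\vartheta-b|\leq1/U$. If $UV\lambda\leq r$, then \eqref{eq:blocks} proves the lemma.

Suppose that $UV\lambda>r$, so that $\lambda>U^{-2}$. Choose coprime $b',r'$ with $r'\leq2/\lambda$ and $|r'\vartheta-b'|\leq\lambda/2$. Then $b'/r'\neq b/r$, and hence $1\leq r'\lambda+r\lambda/2\leq r'\lambda+1/2$. Thus $r'\asymp1/\lambda$. Applying \eqref{eq:blocks} with $r'$ gives the bound $O((U+1/\lambda)\log(2U))$, which proves the lemma in this case.
\end{proof}

\section{Proof of first main estimate}\label{sec:first}

We now prove Proposition~\ref{prop:first}. Fix $i$, and write $\cH=\cH_i$ and $\sigma=\sigma_i$.

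Let $\omega=e(1/3)$, let $\mu_6$ be the group of units of $\Z[\omega]$, and write $\Tr z=z+\bar z$. Given $z\in\Z[\omega]$, put $x=\Tr z$ and $y=\Tr(\omega z)$. The six numbers $\Tr(\zeta z)$ with $\zeta\in\mu_6$ are $\pm x,\pm y,\pm(x+y)$, and $x^2+xy+y^2=3|z|^2$. So the numbers $h+\Tr(\zeta z)$ form a hexagon with centre $h$ and norm $3|z|^2$.

Factorise $\ell_j=\pi_j\bar\pi_j$ in $\Z[\omega]$, and let $\Xi$ be the set of elements
\[
\xi_{\mathbf a}=\prod_{j=1}^K\pi_j^{a_j}\bar\pi_j^{E-a_j},\qquad\mathbf a\in\{0,1,\ldots,E\}^K.
\]
These elements are pairwise non-associate and satisfy $|\xi|^2=\cD$. Moreover,
\begin{equation}\label{eq:Xisize}
|\Xi|=(E+1)^K\geq L^{15}.
\end{equation}

Let $\Lambda'(n)$ equal $\log n$ if $n$ is prime and $0$ otherwise. Let $\widetilde\Lambda$ be the Siegel model for $X=\lceil3P\rceil$, with its associated parameter $Y$. For $h\in\cH$ and $\eta\in\Z[\omega]$ with $|\eta|^2\leq M$, define
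\[
Z(h,\eta)=\E_{\xi\in\Xi}\prod_{\zeta\in\mu_6}\Lambda'\big(h+W\Tr(\zeta\xi\eta)\big),\qquad
\widetilde Z(h,\eta)=\E_{\xi\in\Xi}\prod_{\zeta\in\mu_6}\widetilde\Lambda\big(h+W\Tr(\zeta\xi\eta)\big).
\]
We have $|W\Tr(\zeta\xi\eta)|\leq2(RM)^{1/2}=P/2$, so all the arguments lie in $[X]$. If $Z(h,\eta)\neq0$, then there is a prime hexagon with centre $h$ and norm $3R|\eta|^2$.

We first show that $Z$ is close to $\widetilde Z$, and then that $\widetilde Z$ is nearly constant.

\begin{lemma}[Passing to the Siegel model]\label{lem:replace}
We have
\[
\sum_{h\in\cH}\sum_{|\eta|^2\leq M}\big(Z(h,\eta)-\widetilde Z(h,\eta)\big)^2\ll PML^{-3}.
\]
\end{lemma}

\begin{proof}
Choose a prime $N'\in(2^{14}X,2^{15}X]$. View $\phi_0=\widetilde\Lambda1_{[X]}$ and $\phi_1=(\Lambda'-\widetilde\Lambda)1_{[X]}$ as functions on $\Z/N'\Z$. Both are $O(L)$. The function $(\Lambda-\Lambda')1_{[X]}$ is supported on $O(X^{1/2})$ points, so its $U^{13}$ norm is $O(LX^{-2^{-14}})$. Theorem~\ref{thm:leng} therefore gives
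\begin{equation}\label{eq:phione}
\|\phi_1\|_{U^{13}}\ll\exp(-L^{c_0}).
\end{equation}

Expanding $\Lambda'=\phi_0+\phi_1$ on $[X]$ expresses $Z-\widetilde Z$ as the sum of the $63$ functions
\[
Z_{\mathbf t}(h,\eta)=\E_{\xi\in\Xi}\prod_{\zeta\in\mu_6}\phi_{t_\zeta}\big(h+W\Tr(\zeta\xi\eta)\big),\qquad\mathbf0\neq\mathbf t\in\{0,1\}^{\mu_6}.
\]
Write $\eta=x+y\omega$. If $|\eta|^2\leq M$, then $x$ and $y$ lie in $I=[-2\sqrt M,2\sqrt M]\cap\Z$, which we also view as a subset of $\Z/N'\Z$. Since $Z_{\mathbf t}^2\geq0$, we may enlarge the range of summation to get
\[
\sum_{h\in\cH}\sum_{|\eta|^2\leq M}Z_{\mathbf t}(h,\eta)^2\leq\E_{\xi,\xi'\in\Xi}\,\Sigma(\xi,\xi'),
\]
where
\[
\Sigma(\xi,\xi')=\sum_{h,x,y\in\Z/N'\Z}1_I(x)1_I(y)\prod_{\zeta\in\mu_6}\phi_{t_\zeta}\big(h+W\Tr(\zeta\xi\eta)\big)\phi_{t_\zeta}\big(h+W\Tr(\zeta\xi'\eta)\big).
\]
We always have $\Sigma(\xi,\xi')\ll PML^{12}$. By \eqref{eq:Xisize}, the pairs with $\xi=\xi'$ contribute $O(PML^{-3})$ to the average.

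Let $\xi\neq\xi'$. The twelve elements $\zeta\xi,\zeta\xi'$ are then distinct. For two of them, say $\gamma\neq\gamma'$, the integers $W\Tr(\gamma-\gamma')$ and $W\Tr(\omega(\gamma-\gamma'))$ are not both zero, and they have absolute value at most $4R^{1/2}<N'$. Thus the twelve linear forms
\[
(h,x,y)\longmapsto h+W\Tr(\gamma)x+W\Tr(\omega\gamma)y
\]
are distinct modulo $N'$. Each has coefficient $1$ on $h$. Together with $x$ and $y$, they therefore form a system of fourteen pairwise non-proportional forms. Lemma~\ref{lem:gvn} and \eqref{eq:phione} give
\[
\Sigma(\xi,\xi')\ll P^3L^{11}\exp(-L^{c_0})\ll PM\cdot RL^{11}\exp(-L^{c_0}).
\]
This is $O(PML^{-3})$ by \eqref{eq:Rsize}, since $\delta=c_0/2$.
\end{proof}

If the Siegel zero exists, let $p_*$ be the largest prime factor of $\widetilde q$. The $L$-function of any fixed character has no zeros near $1$, so $\widetilde q\to\infty$ as $N\to\infty$. As the conductor of a quadratic character, $\widetilde q$ has squarefree odd part and is not divisible by $16$. It follows that $p_*\to\infty$, and we may assume that $w^2<p_*\leq Y$. If there is no Siegel zero, all terms involving $p_*$ are to be omitted.

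Call a prime $p$ \emph{singular} for an integer tuple $(b_1,\ldots,b_t)$ if $w<p\leq Y$ and $b_j\equiv b_{j'}\pmod p$ for some $j\neq j'$.

\begin{lemma}[Correlations of the Siegel model]\label{lem:correlation}
Let $t\leq12$, and let $b_1,\ldots,b_t$ be multiples of $W$ with $|b_j|\leq P/2$. Then
\[
\Big(\frac{\varphi(W)}{W}\Big)^t\,\E_{h\in\cH}\prod_{j=1}^t\widetilde\Lambda(h+b_j)
=1+O\Big(\frac1w+1_{p_*\textnormal{ singular}}+\sum_{p\textnormal{ singular}}\frac{(\log p)^{12}}{p}\Big).
\]
\end{lemma}

\begin{proof}
For $w<p\leq Y$, let $k_p$ be the number of residue classes modulo $p$ occupied by the $b_j$, and put
\[
\beta_p=\E_{a\in\Z/p\Z}\prod_{j=1}^t\Lambda_p(a+b_j)=\Big(1-\frac1p\Big)^{-t}\Big(1-\frac{k_p}p\Big)\geq\frac12.
\]
Let $q_1=\operatorname{lcm}(W,\widetilde q)\leq WY$. Since $8\mid W$, the number $q_1$ is $W$ times the product of the primes $p>w$ dividing $\widetilde q$.

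Let $I\subset(P,2P]$ be an interval of length $|I|$, and fix a residue class $a$ modulo $q_1$. We sift by the primes $p\leq Y$ not dividing $q_1$, using the fundamental lemma \cite[Fundamental Lemma~6.3]{IK} in dimension $12$ and with level $P^{1/2}$. The sifting variable is $\gg L^{9/10}$, and the remainder terms add up to $O(P^{2/3})$. Therefore
\[
\sum_{\substack{h\in I\\ h\equiv a\ (\mathrm{mod}\ q_1)}}\prod_{j=1}^t\prod_{p\leq Y}\Lambda_p(h+b_j)
=\frac{|I|}{q_1}\Big(\prod_{p\mid q_1}\prod_{j=1}^t\Lambda_p(a+b_j)\Big)\prod_{\substack{p\leq Y\\ p\nmid q_1}}\beta_p+O\Big(\frac P{q_1}e^{-\sqrt L}\Big).
\]

Given $J\subset[t]$, multiply by $\prod_{j\in J}\widetilde\chi(a+b_j)$ and sum over the classes $a$ with $a\equiv\sigma\pmod W$. The character $\widetilde\chi$ is the product of a real character modulo $W$ and the Legendre symbols modulo the primes $p>w$ dividing $\widetilde q$. The first of these factors is constant on the classes in question, because $a+b_j\equiv\sigma\pmod W$. By the Chinese remainder theorem,
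\begin{equation}\label{eq:twisted}
\sum_{h\in I\cap\cH}\prod_{j\in J}\widetilde\chi(h+b_j)\prod_{j=1}^t\prod_{p\leq Y}\Lambda_p(h+b_j)
=\pm\frac{|I|}W\Big(\frac W{\varphi(W)}\Big)^t\prod_{w<p\leq Y}\beta_{p,J}+O\Big(\frac PWe^{-\sqrt L}\Big).
\end{equation}
Here we take only $J=\emptyset$ if there is no Siegel zero, and the sign is positive for $J=\emptyset$. The local factors are $\beta_{p,J}=\beta_p$ for $p\nmid\widetilde q$, and
\[
\beta_{p,J}=\E_{a\in\Z/p\Z}\prod_{j\in J}\Big(\frac{a+b_j}p\Big)\prod_{j=1}^t\Lambda_p(a+b_j)\qquad\text{for }p\mid\widetilde q.
\]

In all cases $|\beta_{p,J}|\leq\beta_p$. Suppose that $J\neq\emptyset$ and that $p_*$ is not singular. Then the polynomial $\prod_{j\in J}(a+b_j)$ in $a$ is non-constant and squarefree modulo $p_*$, while $\prod_j\Lambda_{p_*}(a+b_j)$ is constant outside at most $12$ classes. Weil's bound \cite[Theorem~11.23]{IK} gives $\beta_{p_*,J}\ll p_*^{-1/2}\ll\beta_{p_*}/w$.

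Now expand the product of the factors $1-\widetilde\chi(h+b_j)(h+b_j)^{\widetilde\beta-1}$. The weight $\prod_{j\in J}(h+b_j)^{\widetilde\beta-1}$ is monotonic in $h$ and lies in $(0,1]$, so partial summation and \eqref{eq:twisted} bound each term with $J\neq\emptyset$. We find that the left-hand side in the lemma equals
\begin{equation}\label{eq:almost}
\Big(1+O\big(1/w+1_{p_*\textnormal{ singular}}\big)\Big)\prod_{w<p\leq Y}\beta_p+O(1/w).
\end{equation}

Finally, $(1-1/p)^{-t}(1-t/p)=1+O(p^{-2})$, and so
\[
\prod_{w<p\leq Y}\beta_p=\big(1+O(1/w)\big)\prod_{p\textnormal{ singular}}\frac{p-k_p}{p-t}.
\]
Each factor in the last product lies in $[1,1+12/p]$, as $w$ is large. Expanding according to the largest prime that occurs, we have
\[
\prod_{p\textnormal{ singular}}\Big(1+\frac{12}p\Big)-1\leq\sum_{p\textnormal{ singular}}\frac{12}p\prod_{p'<p}\Big(1+\frac{12}{p'}\Big)\ll\sum_{p\textnormal{ singular}}\frac{(\log p)^{12}}p.
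\]
Inserting this into \eqref{eq:almost} proves the lemma.
\end{proof}

Call $\eta\in\Z[\omega]$ \emph{primitive} if it is not divisible by any rational prime. The next estimate holds for each primitive $\eta$ separately. This matters because $\cN$ has density zero.

\begin{lemma}[Singular primes are rare]\label{lem:singular}
Let $\eta$ be primitive and let $w<p\leq Y$ be prime. The proportion of pairs $(\xi,\xi')\in\Xi^2$ for which $p$ is singular for the twelve numbers
\[
W\Tr(\zeta\xi\eta),\quad W\Tr(\zeta\xi'\eta)\qquad(\zeta\in\mu_6)
\]
is $O((\log p)^{-15})$.
\end{lemma}

\begin{proof}
As $p$ is unramified and $\eta$ is primitive, some prime ideal $\fp$ above $p$ does not divide $\eta$. We first bound the proportion of $\Xi$ that lies in one residue class modulo $\fp$.

Suppose that $\xi_{\mathbf a}\equiv\xi_{\mathbf a'}\pmod\fp$ with $\mathbf a\neq\mathbf a'$. The greatest common divisor of these two elements is coprime to $\fp$, because $p>\ell_K$. Cancelling it leaves $\kappa\equiv\bar\kappa\pmod\fp$, where $\kappa\neq\bar\kappa$ and $|\kappa|^2=\prod_j\ell_j^{|a_j-a_j'|}$. Hence
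\[
p\leq|\kappa-\bar\kappa|^2\leq4\prod_{j=1}^K\ell_j^{|a_j-a_j'|},
\]
and so $\max_j|a_j-a_j'|\gg\log p$. A residue class therefore contains $O((1+E/\log p)^K)$ elements of $\Xi$. By \eqref{eq:Xisize}, their proportion is
\begin{equation}\label{eq:class}
\ll(\log p)^{-K}+L^{-15}\ll(\log p)^{-15}.
\end{equation}

Next let $\gamma\in\Z[\omega]\setminus\fp$ and $c\in\Z$, and suppose that
\begin{equation}\label{eq:trace}
\Tr(\gamma\xi\eta)\equiv c\pmod p.
\end{equation}
Multiplying by $z=\xi\eta$ gives
\[
\gamma z^2-cz+\bar\gamma\cD|\eta|^2\equiv0\pmod\fp.
\]
The coefficients of this quadratic do not depend on $\xi$. So $z$, and with it $\xi$, lies in one of at most two classes modulo $\fp$. By \eqref{eq:class}, the proportion of $\xi\in\Xi$ satisfying \eqref{eq:trace} is $O((\log p)^{-15})$.

Since $p\nmid W$, a congruence between two of the first six numbers in the lemma has the form \eqref{eq:trace} with $c=0$ and $\gamma=\zeta-\zeta'$. Here $|\gamma|^2\in\{1,3,4\}$, so $\gamma\notin\fp$. The same applies to the last six numbers, with $\xi'$ in place of $\xi$. For fixed $\xi'$, a congruence between the two groups has the form \eqref{eq:trace} with $\gamma=\zeta$ and $c=\Tr(\zeta'\xi'\eta)$. Summing over the $66$ pairs completes the proof.
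\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:first}]
Put $c_W=(W/\varphi(W))^6\geq1$, and let $\eta$ be primitive with $|\eta|^2\leq M$. Apply Lemma~\ref{lem:correlation} with $t=6$ and $t=12$, and average the error terms by Lemma~\ref{lem:singular}. For $k=1,2$ this gives
\[
\E_{h\in\cH}\Big(\frac{\widetilde Z(h,\eta)}{c_W}\Big)^k=1+O\Big(\frac1{\log w}+\sum_{p>w}\frac1{p(\log p)^3}\Big)=1+O\Big(\frac1{\log w}\Big).
\]
Hence
\begin{equation}\label{eq:variance}
\E_{h\in\cH}\Big(\frac{\widetilde Z(h,\eta)}{c_W}-1\Big)^2\ll\frac1{\log w}.
\end{equation}

Every prime factor of an integer $n\in\cN$ splits in $\Z[\omega]$. Choosing one prime element above each of them, we obtain a primitive $\eta_n$ with $|\eta_n|^2=n$. If $g(h,n)=0$, then $Z(h,\eta_n)=0$. So for all $(h,n)\in\cH\times\cN$ we have
\[
1-g(h,n)\leq2\Big(\frac{\widetilde Z(h,\eta_n)}{c_W}-1\Big)^2+2\big(Z(h,\eta_n)-\widetilde Z(h,\eta_n)\big)^2.
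\]
We average this inequality, using \eqref{eq:variance} and Lemmas~\ref{lem:replace} and~\ref{lem:wirsing}. The result is
\[
0\leq1-\langle g\rangle_i\ll\frac1{\log w}+\frac{PML^{-3}}{|\cH||\cN|}\ll\frac1{\log w}+WL^{-5/2}\ll\frac1{\log w}.\qedhere
\]
\end{proof}

\section{Proof of second main estimate}\label{sec:second}

This step is a comparison of the constants in Lemmas~\ref{lem:halfdim} and~\ref{lem:wirsing}.

\begin{proof}[Proof of Proposition~\ref{prop:second}]
Take the weights $\lambda_d$ from Lemma~\ref{lem:halfdim}, with $D$ as in \eqref{eq:level}. Then $\nu\geq0$. Each $n\in\cN$ is congruent to $1$ modulo $3$ and has no prime factor congruent to $2$ modulo $3$, so $\nu\geq1_{\cN}$ and $C_\nu\geq1$. Moreover,
\[
\sum_{n\leq M}\nu(n)=\frac M3\sum_d\frac{\lambda_d}d+O(D)\leq\big(1+o(1)\big)\frac M3\Big(\frac{2e^{\gamma_0}}\pi\Big)^{1/2}\mathcal V(D^{1/2}).
\]
By Lemma~\ref{lem:wirsing}, \eqref{eq:mertens} and \eqref{eq:Rsize},
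\[
C_\nu\leq\big(1+o(1)\big)\frac{\mathcal V(D^{1/2})}{\sqrt2\,\mathcal V(M)}=\big(1+o(1)\big)\Big(\frac{\log M}{\log D}\Big)^{1/2}=\Big(\frac{50}{13}\Big)^{1/2}+o(1).
\]
Since $(50/13)^{1/2}=1.961\ldots$, we have $C_\nu\leq1.97$ for large $N$.
\end{proof}

\section{Proof of third main estimate}\label{sec:third}

The proof of Proposition~\ref{prop:third} needs three lemmas. In this section $\|\cdot\|_2$ is the norm in $L^2[0,1]$.

\begin{lemma}[Mean values for the single primes]\label{lem:means}
We have
\begin{align*}
\|f_2f_3\|_2^2&\ll P^{-1.76+\eps},&\|f_1f_2f_3\|_2^2&\ll P^{-2.76+\eps},\\
\|f_4f_5f_6f_7\|_2^2&\ll P^{-3.149},&\|f_4f_5f_6f_7f_8\|_2^2&\ll P^{-3.765}.
\end{align*}
\end{lemma}

\begin{proof}
By the divisor bound, the equation $x_1^5-x_2^5=x_3^5-x_4^5$ has $O(X^{2+\eps})$ solutions in $[X]$. This gives $\|f_2f_3\|_2^2\ll P^\eps(P_2P_3)^{-1}$ and $\|f_7f_8\|_2^2\ll P^\eps(P_7P_8)^{-1}$.

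We attach the other factors one at a time by Lemma~\ref{lem:davenport}, with $X=P_j$ and with $\cA$ the set of frequencies of the product $A$ already formed. After normalisation, the conclusion of that lemma is $\|f_jA\|_2^2\ll P^\eps P_j^{-1}\|A\|_2^2$. The following table verifies its hypotheses. The bounds for $\max\cA$ and $|\cA|$ hold up to absolute constants.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c|c|c|c}
j&A&k&\theta&\max\cA&|\cA|&X^{k+1-(2^k-1)\theta}\\ \hline
1&f_2f_3&2&2/5&X^{22/5}&X^{1.76}&X^{1.8}\\
6&f_7f_8&2&2/5&X^{22/5}&X^{1.76}&X^{1.8}\\
5&f_6f_7f_8&2&1/5&X^{21/5}&X^{2.32}&X^{2.4}\\
4&f_5f_6f_7f_8&3&1/6&X^{25/6}&X^{2.77}&X^{17/6}
\end{array}
\]
The last three rows remain valid if $f_8$ is omitted, in which case we start from $\|f_7\|_2^2\ll P^\eps P_7^{-1}$. The lemma follows, since
\[
P_2P_3=P^{1.76},\qquad P_1P_2P_3\geq P^{2.76},\qquad P_4\cdots P_7=P^{3.1493\ldots},\qquad P_4\cdots P_8=P^{3.7653\ldots}.\qedhere
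\]
\end{proof}

The first part of the next lemma treats a hexagon like a square, as in \cite{KW98}. The second part is a case of Br\"udern's pruning lemma~\cite{Br}.

\begin{lemma}[Mixed mean values]\label{lem:mixed}
Let $A$ be a product of some of $f_1,\ldots,f_8$. For $u\in\{g,\nu\}$, $i\in\{1,2\}$ and $1\leq T\leq P^2$, we have
\begin{align}
\|G_i(\,\cdot\,;u)A\|_2^2&\ll P^\eps\big(P^{-2}\|A\|_2^2+P^{-5}\big),\label{eq:hexmean}\\
\int_{\fM(T)}\frac{|A(\alpha)|^2}{\hgt(\alpha)}\dd\alpha&\ll P^{-5+\eps}\big(T\|A\|_2^2+1\big).\label{eq:prune}
\end{align}
\end{lemma}

\begin{proof}
Write $|A(\alpha)|^2=\sum_m\psi(m)e(\alpha m)$. The coefficients are non-negative and supported on $|m|\ll N$. They satisfy $\psi(0)=\|A\|_2^2$ and $\sum_m\psi(m)=A(0)^2\ll1$.

The Cauchy--Schwarz inequality gives
\[
|G_i(\alpha;u)|^2\ll P^{-5+\eps}\sum_{h\in\cH_i}\Big|\sum_{n\leq M}u(h,n)e(\alpha\Phi(h,n))\Big|^2.
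\]
Since $u\ll P^\eps$, the left-hand side of \eqref{eq:hexmean} is $\ll P^{-5+\eps}\sum_m\psi(m)s(m)$, where $s(m)$ counts the solutions of
\[
\Phi(h,n)-\Phi(h,n')=60Rh(n-n')\big(2h^2+3R(n+n')\big)=-m
\]
with $h\in\cH_i$ and $n,n'\in[M]$. If $m=0$, then $n=n'$, so $s(0)\leq P^3$. If $m\neq0$, then $h$ and $n-n'$ divide $m$ and together determine $n+n'$, so $s(m)\ll P^\eps$. This proves \eqref{eq:hexmean}.

The left-hand side of \eqref{eq:prune} is at most
\[
\sum_{q\leq T}\int_{-1/2}^{1/2}\frac1q\sum_{a=1}^q\frac{|A(a/q+\beta)|^2}{1+P^5|\beta|}\dd\beta\ll P^{-5}L\sum_{q\leq T}\ \sum_{m\equiv0\ (\mathrm{mod}\ q)}\psi(m).
\]
The terms with $m=0$ contribute at most $T\|A\|_2^2$ to the double sum. By the divisor bound, the other terms contribute $O(P^\eps)$.
\end{proof}

\begin{lemma}[Pointwise bound for the majorant]\label{lem:weyl}
For $i\in\{1,2\}$ and all real $\alpha$,
\[
G_i(\alpha;\nu)\ll P^\eps\big(P^{-0.74}+\hgt(\alpha)^{-1/2}\big).
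\]
\end{lemma}

\begin{proof}
Inserting the definition of $\nu$, we obtain
\[
G_i(\alpha;\nu)\ll P^{-3+\eps}\sum_{\substack{d\leq D\\ 3\nmid d}}\Sigma_d,\qquad\text{where}\quad
\Sigma_d=\sum_{h\in\cH_i}\Big|\sum_{\substack{n\leq M,\ d\mid n\\ n\equiv1\ (\mathrm{mod}\ 3)}}e(\alpha\Phi(h,n))\Big|.
\]
Fix $d$ and put $V=P^2/d$. In the inner sum we can write $n=3dm+n_0$, where $n_0$ depends only on $d$ and $m$ runs over at most $V$ consecutive integers. As a polynomial in $m$, the quantity $\Phi(h,n)$ is quadratic with leading coefficient $1620R^2hd^2$. The Cauchy--Schwarz inequality and one Weyl differencing give
\[
\Sigma_d^2\ll P\sum_{h\in\cH_i}\Big(V+\sum_{1\leq j\leq V}\min\big(V,\|3240R^2hjd^2\alpha\|^{-1}\big)\Big).
\]
The integer $l=3240R^2hj$ is at most $U=6480R^2PV$, and each value of $l$ arises $O(P^\eps)$ times. We apply Lemma~\ref{lem:minsum} with $\vartheta=d^2\alpha$. As $UV\geq PV^2=P^5/d^2$, there are integers $b$ and $r\geq1$, depending on $d$, such that
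\[
\Sigma_d^2\ll P^{2+\eps}V\Big(1+\frac V{\varrho_d}\Big),\qquad\text{where}\quad\varrho_d=r\Big(1+P^5\Big|\alpha-\frac b{rd^2}\Big|\Big).
\]
Summing over $d$, we deduce that
\begin{equation}\label{eq:weylsplit}
G_i(\alpha;\nu)\ll P^\eps\Big(\frac{D^{1/2}}P+\sum_{\substack{d\leq D,\ 3\nmid d\\ \varrho_d\leq P^2/d}}\frac1{d\,\varrho_d^{1/2}}\Big).
\end{equation}
Here $D^{1/2}/P=P^{-0.74}$.

For $d$ in the last sum, write $b/(rd^2)=a/q$ in lowest terms. Then $\varrho_d=(r/q)\hgt(\alpha;a/q)$. Since $q\mid rd^2$, we have $q\leq r(q,d)^2\leq rd^2$. Therefore
\[
\varrho_d^{-1/2}\leq(q,d)\hgt(\alpha;a/q)^{-1/2}\qquad\text{and}\qquad\hgt(\alpha;a/q)\leq d^2\varrho_d\leq P^2D=P^{2.52}.
\]
We also have $\sum_{d\leq D}(q,d)/d\ll\tau(q)L$, where $\tau$ is the divisor function. The sum in \eqref{eq:weylsplit} is thus
\begin{equation}\label{eq:fractions}
\ll P^\eps\sum_{a/q:\ \hgt(\alpha;a/q)\leq P^{2.52}}\hgt(\alpha;a/q)^{-1/2}.
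\end{equation}

The fractions in \eqref{eq:fractions} with $Q\leq q<2Q$ lie within $P^{-2.48}/Q$ of $\alpha$, and they are at least $(2Q)^{-2}$ apart. So there are $O(1+QP^{-2.48})$ of them. Summing over dyadic $Q\leq P^{2.52}$ shows that \eqref{eq:fractions} has $O(P^{0.04})$ terms. By \eqref{eq:unique}, all but at most one of these terms are smaller than $P^{-1}$. Hence \eqref{eq:fractions} is $\ll P^\eps(P^{-0.96}+\hgt(\alpha)^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:third}]
The two indices play the same role, so assume that $u_2=\nu$ and write $G=G_1(\,\cdot\,;u_1)$. Outside $\fM(P^{3/2})$ we have $\hgt(\alpha)^{-1/2}\leq P^{-0.75}$. By Lemma~\ref{lem:weyl}, the integral in the proposition is therefore $\ll P^\eps(I_1+I_2)$, where
\[
I_1=P^{-0.74}\int_0^1|GF|\dd\alpha,\qquad I_2=\int_{\fm\cap\fM(P^{3/2})}\frac{|GF|}{\hgt(\alpha)^{1/2}}\dd\alpha.
\]

For $I_1$ we group $G$ with the shorter chain. Lemma~\ref{lem:means} and \eqref{eq:hexmean} give $\|Gf_1f_2f_3\|_2^2\ll P^{-4.76+\eps}$, and so
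\[
I_1\leq P^{-0.74}\|Gf_1f_2f_3\|_2\|f_4\cdots f_8\|_2\ll P^{-0.74-2.38-1.8825+\eps}=P^{-5.0025+\eps}.
\]

For $I_2$ we group $G$ with four members of the longer chain:
\[
I_2\leq\sup_{\alpha\in\fm}|f_1(\alpha)|\cdot\|Gf_4f_5f_6f_7\|_2\cdot\Big(\int_{\fM(P^{3/2})}\frac{|f_2f_3|^2}{\hgt(\alpha)}\dd\alpha\Big)^{1/2}.
\]
Since $3.149>3$ and $1.76>3/2$, Lemmas~\ref{lem:means} and~\ref{lem:mixed} show that the second and third factors are both $O(P^{-5/2+\eps})$.

It remains to bound $f_1$ on $\fm$. Put $T=\frac12P^{1/10}$. Dirichlet's theorem gives a reduced fraction with $q\leq P^5/T$ and $|q\alpha-a|<TP^{-5}$. If $\alpha\in\fm$, then $q>T$, and Lemma~\ref{lem:primesums}(i) gives $f_1(\alpha)\ll P^{-1/2560+\eps}$. Thus $I_2\ll P^{-5-1/2560+\eps}$, and the proposition follows.
\end{proof}

\section{Proof of last main estimate}\label{sec:last}

We begin with the singular series for eight fifth powers of primes. Define
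\[
S^*(q,a)=\sum_{\substack{1\leq x\leq q\\(x,q)=1}}e\Big(\frac{ax^5}q\Big),\qquad
B(q,m)=\sum_{\substack{1\leq a\leq q\\(a,q)=1}}\Big(\frac{S^*(q,a)}{\varphi(q)}\Big)^8e\Big(-\frac{am}q\Big),\qquad
\fS(m)=\sum_{q=1}^\infty B(q,m).
\]
We use two facts from \cite[Lemmas~8.3 and~8.5]{Hua65}, both for $(a,q)=1$. First, $S^*(q,a)\ll q^{1/2+\eps}$. Second, $S^*(q,a)=0$ if $q=p^k$ with $p\neq5$ and $k\geq2$, or with $p=5$ and $k\geq3$. The first fact gives
\begin{equation}\label{eq:Bbound}
B(q,m)\ll q^{-2}
\end{equation}
uniformly in $m$. We put
\[
N_0=N-6\sigma_1-6\sigma_2\qquad\text{and}\qquad\fS_0=\fS(N_0).
\]

\begin{lemma}\label{lem:series}
We have $1\ll\fS_0\ll1$.
\end{lemma}

\begin{proof}
The upper bound follows from \eqref{eq:Bbound}. Let $q_5=25$, and let $q_p=p$ for $p\neq5$. Since $B(q,m)$ is multiplicative in $q$, orthogonality gives
\[
\fS_0=\prod_p\frac{q_p}{\varphi(q_p)^8}\,\#\big\{x_1,\ldots,x_8\in(\Z/q_p\Z)^\times:\ x_1^5+\cdots+x_8^5\equiv N_0\ (\mathrm{mod}\ q_p)\big\}.
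\]
The factors are $1+O(p^{-2})$ uniformly in $N_0$. It is therefore enough to show that each congruence has a solution.

For $p=2$ this holds because $N_0$ is even. For $p=5$, the fifth powers of the units modulo $25$ are $\pm1$ and $\pm7$. Every even integer in $[-24,24]$ is a sum of eight of these four numbers, and these integers cover all classes modulo $25$.

For $p=11$, the fifth powers of the units are $\pm1$, and sums of eight of them cover every class except $\pm1$. By Definition~\ref{def:g}, either $N_0=N\not\equiv\pm1\pmod{11}$, or $N_0=N-12$ is congruent to $0$ or $-2$ modulo $11$.

For any other prime $p\not\equiv1\pmod5$, every unit is a fifth power, and every class is a sum of eight units. The remaining primes satisfy $p\equiv1\pmod5$ and $p\geq31$. For these, the Cauchy--Davenport theorem shows that the sums cover at least $\min\{p,\,8(p-1)/5-7\}=p$ classes.
\end{proof}

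\begin{proof}[Proof of Proposition~\ref{prop:last}]
We may again assume that $u_2=\nu$. Note that
\begin{equation}\label{eq:trivial}
|G_i(\alpha;u_i)|\leq\langle u_i\rangle_i\leq2.
\end{equation}
Let $c_3=8c_2+2$. Let $\fN\subset\fM$ be the set of $\alpha=a/q+\beta$ with $(a,q)=1$, $q\leq L^{c_3}$ and $|\beta|\leq L^{c_3}P^{-5}$.

\smallskip
\noindent\textit{The contribution of $\fM\setminus\fN$.}
Let $\alpha=a/q+\beta$ with $q(1+P^5|\beta|)\leq P^{1/10}$. Since each $P_j$ is at least $P^{77/125}$, the third term dominates in Lemma~\ref{lem:primesums}(ii), and it also exceeds the contribution of the proper prime powers. Hence
\[
f_j(\alpha)\ll L^{c_2}q^{-1/2+\eps}(1+P_j^5|\beta|)^{-1/2}.
\]
As $P_1,P_4\geq P$, we obtain
\begin{equation}\label{eq:Fmajor}
F(\alpha)\ll L^{8c_2}q^{-7/2}(1+P^5|\beta|)^{-1}.
\end{equation}

We need further decay in $\beta$, which comes from $G_2$. Suppose that $\beta\neq0$, fix $n\leq M$, and split $\cH_2$ into $q$ progressions of common difference $qW$. The factor $e(a\Phi(h,n)/q)$ is constant on each progression. On $(P,2P]$ the derivative $\partial\Phi/\partial h$ is increasing and of order $P^4$. So, as a function of the index along a progression, $\beta\Phi(h,n)$ has a monotonic derivative of order $qW|\beta|P^4=o(1)$. By the Kusmin--Landau inequality,
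\[
\sum_{h\in\cH_2}e(\alpha\Phi(h,n))\ll\frac q{qW|\beta|P^4}\ll\frac{|\cH_2|}{P^5|\beta|}.
\]
The weight $\nu$ is non-negative and independent of $h$. Together with \eqref{eq:trivial}, this gives $G_2(\alpha;\nu)\ll(1+P^5|\beta|)^{-1}$. Combining this bound with \eqref{eq:trivial} and \eqref{eq:Fmajor}, we get
\begin{equation}\label{eq:pruned}
\int_{\fM\setminus\fN}|G_1(\alpha;u_1)G_2(\alpha;\nu)F(\alpha)|\dd\alpha\ll P^{-5}L^{8c_2}\Big(\sum_{q>L^{c_3}}q^{-5/2}+L^{-c_3}\Big)\ll P^{-5}L^{-2}.
\end{equation}

\smallskip
\noindent\textit{The contribution of $\fN$.}
For $\alpha=a/q+\beta\in\fN$, the Siegel--Walfisz theorem and partial summation give
\[
f_j(\alpha)=\frac{S^*(q,a)}{\varphi(q)}v_j(\beta)+O_w(L^{-4c_3}),\qquad\text{where}\quad v_j(\beta)=\frac1{P_j}\int_{P_j}^{2P_j}e(\beta t^5)\dd t.
\]
We have $v_j(\beta)\ll(1+P_j^5|\beta|)^{-1}$, so that $v_1(\beta)\cdots v_8(\beta)\ll(1+P^5|\beta|)^{-2}$. The set $\fN$ has measure $O(L^{3c_3}P^{-5})$. Using \eqref{eq:Bbound}, we can complete the sum over $q$ and the integral over $\beta$. Uniformly in $m\in\Z$, this gives
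\begin{equation}\label{eq:eight}
\int_{\fN}F(\alpha)e(-\alpha m)\dd\alpha=\fS(m)J(m)+O_w(P^{-5}L^{-2}),
\end{equation}
where
\[
J(m)=\int_{\R}v_1(\beta)\cdots v_8(\beta)e(-\beta m)\dd\beta.
\]

We apply \eqref{eq:eight} with
\[
m=N-\Phi(h_1,n_1)-\Phi(h_2,n_2)\qquad(h_i\in\cH_i,\ n_i\leq M).
\]
Since $W\mid R$, we have $\Phi(h_i,n_i)\equiv6\sigma_i\pmod W$, and hence $m\equiv N_0\pmod W$. Every $q\leq w$ divides $W$, so $B(q,m)=B(q,N_0)$ for these $q$. By \eqref{eq:Bbound},
\[
\fS(m)=\fS_0+O(1/w).
\]

By Fourier inversion, $J$ is the density of $t_1^5+\cdots+t_8^5$, where the $t_j$ are independent and uniformly distributed on $(P_j,2P_j]$. The density of $t_1^5$ is $(5P_1)^{-1}y^{-4/5}$ for $(2/3)^5N<y<(4/3)^5N$. For all values of the other variables, we have
\[
m-t_2^5-\cdots-t_8^5=N+O(P^5)=N\big(1+O(w^{-5})\big).
\]
It follows that
\[
J(m)=\frac3{10N}\big(1+O(w^{-5})\big).
\]

For all these $m$, the integral in \eqref{eq:eight} is therefore $\frac3{10N}(\fS_0+O(1/w))$. Multiply by $u_1(h_1,n_1)u_2(h_2,n_2)/(|\cH_1||\cH_2||\cN|^2)$ and sum over $h_1,n_1,h_2,n_2$. In view of \eqref{eq:trivial}, the result is
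\[
\int_{\fN}G_1(\alpha;u_1)G_2(\alpha;u_2)F(\alpha)e(-\alpha N)\dd\alpha=\frac3{10N}\Big(\fS_0\langle u_1\rangle_1\langle u_2\rangle_2+O(1/w)\Big).
\]
Together with \eqref{eq:pruned} and Lemma~\ref{lem:series}, this proves the proposition.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Br} J.~Br\"udern, \emph{A problem in additive number theory}, Math. Proc. Cambridge Philos. Soc. \textbf{103} (1988), 27--33.

\bibitem{BF} J.~Br\"udern and \'E.~Fouvry, \emph{Lagrange's four squares theorem with almost prime variables}, J. Reine Angew. Math. \textbf{454} (1994), 59--96.

\bibitem{CD} S.~Chow and R.~Dietmann, \emph{A linear bound in Waring's problem}, arXiv:2611.29821.

\bibitem{Da} H.~Davenport, \emph{On sums of positive integral $k$th powers}, Amer. J. Math. \textbf{64} (1942), 189--198.

\bibitem{FH} N.~Frantzikinakis and B.~Host, \emph{Higher order Fourier analysis of multiplicative functions and applications}, J. Amer. Math. Soc. \textbf{30} (2017), 67--157.

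\bibitem{FI} J.~Friedlander and H.~Iwaniec, \emph{Opera de Cribro}, Amer. Math. Soc. Colloq. Publ. 57, 2010.

\bibitem{GW} W.~T. Gowers and J.~Wolf, \emph{The true complexity of a system of linear equations}, Proc. London Math. Soc. (3) \textbf{100} (2010), 155--176.

\bibitem{GS} B.~Green and M.~Sawhney, \emph{Primes of the form $p^2+nq^2$}, arXiv:2410.04189.

\bibitem{GT} B.~Green and T.~Tao, \emph{Linear equations in primes}, Ann. of Math. (2) \textbf{171} (2010), 1753--1850.

\bibitem{Ha} G.~Harman, \emph{Trigonometric sums over primes I}, Mathematika \textbf{28} (1981), 249--254.

\bibitem{Hua38} L.~K. Hua, \emph{Some results in the additive prime-number theory}, Quart. J. Math. Oxford \textbf{9} (1938), 68--80.

\bibitem{Hua65} L.~K. Hua, \emph{Additive Theory of Prime Numbers}, Amer. Math. Soc., Providence, RI, 1965.

\bibitem{Iw} H.~Iwaniec, \emph{The half dimensional sieve}, Acta Arith. \textbf{29} (1976), 69--95.

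\bibitem{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{KW98} K.~Kawada and T.~D. Wooley, \emph{Sums of fifth powers and related topics}, Acta Arith. \textbf{87} (1998), 27--65.

\bibitem{KW01} K.~Kawada and T.~D. Wooley, \emph{On the Waring--Goldbach problem for fourth and fifth powers}, Proc. London Math. Soc. (3) \textbf{83} (2001), 1--50.

\bibitem{KuW} A.~V. Kumchev and T.~D. Wooley, \emph{On the Waring--Goldbach problem for seventh and higher powers}, Monatsh. Math. \textbf{183} (2017), 303--310.

\bibitem{Le} J.~Leng, \emph{Efficient equidistribution of nilsequences}, arXiv:2312.10772.

\bibitem{LSS} J.~Leng, A.~Sah and M.~Sawhney, \emph{Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm}, arXiv:2402.17994.

\bibitem{MTW} L.~Matthiesen, J.~Ter\"av\"ainen and M.~Wang, \emph{Quantitative asymptotics for polynomial patterns in the primes}, arXiv:2405.12190.

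\bibitem{Ren} X.~Ren, \emph{On exponential sums over primes and application in Waring--Goldbach problem}, Sci. China Ser. A \textbf{48} (2005), 785--797.

\bibitem{RT} F.~K. Richter and J.~Ter\"av\"ainen, \emph{Sum-product patterns in the shifted primes}, arXiv:2610.03417.

\bibitem{TT} T.~Tao and J.~Ter\"av\"ainen, \emph{Quantitative bounds for Gowers uniformity of the M\"obius and von Mangoldt functions}, arXiv:2107.02158.

\bibitem{Th} K.~Thanigasalam, \emph{Improvement on Davenport's iterative method and new results in additive number theory I}, Acta Arith. \textbf{46} (1985), 1--31.

\bibitem{Va} R.~C. Vaughan, \emph{The Hardy--Littlewood Method}, second edition, Cambridge University Press, 1997.

\bibitem{VW} R.~C. Vaughan and T.~D. Wooley, \emph{Further improvements in Waring's problem}, Acta Math. \textbf{174} (1995), 147--240.

\bibitem{Wi} E.~Wirsing, \emph{Das asymptotische Verhalten von Summen \"uber multiplikative Funktionen}, Math. Ann. \textbf{143} (1961), 75--102.

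\bibitem{Zh} L.~Zhao, \emph{On the Waring--Goldbach problem for fourth and sixth powers}, Proc. London Math. Soc. (3) \textbf{108} (2014), 1593--1622.

\end{thebibliography}

\end{document}
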